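\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\G}{\Gamma}
\newcommand{\ZG}{\tfrac{1}{\ell}\Z}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[The Atiyah conjecture for generically large covers]{The Atiyah conjecture for generically large covers of projective fourfolds}
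\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^2$-cohomology of Galois covers of complex projective manifolds having no compact subvariety through a very general point. Assuming only that the finite subgroups of the deck group have bounded order, we show that the $L^2$-Betti numbers of degree at most three take the values predicted by the strong Atiyah conjecture. In particular, this holds in all degrees for fourfolds. The cover may contain infinite chains of compact subvarieties, and the main step is to determine the square-summable relations supported on such chains.
\end{abstract}

\maketitle

\tableofcontents

%=====================================
\section{Introduction}

Let $X$ be a smooth connected complex projective variety of dimension $n\geq 1$, and let $\wt X\to X$ be a connected Galois cover with group $\G$. A subvariety of $X$ is called {\it $\G$-finite} if the fundamental group of its normalization has finite image in $\G$. Equivalently, it is the image of a compact subvariety of $\wt X$. The cover is {\it generically large} if no positive-dimensional $\G$-finite subvariety passes through a very general point of $X$. The universal cover of a smooth subvariety of an abelian variety is the basic example.

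Liu, Maxim and Wang \cite{LMW} used Morse theory to prove generic vanishing for smooth subvarieties of semi-abelian varieties. For a very affine manifold and suitable covers, they showed that the only nonzero $L^2$-Betti number is the signed Euler characteristic. Once the cover contains compact subvarieties, vanishing fails. One can still ask whether the $L^2$-Betti numbers $b_k(X)$ are computed by Euler characteristics, and in particular whether they are rational.

Suppose that the finite subgroups of $\G$ have bounded order, and let $\ell$ be the least common multiple of these orders. The {\it strong Atiyah conjecture} predicts that $b_k(X)\in\ZG$, see \cite{At} and \cite[Chapter 10]{Lu}. The known cases rest on hypotheses about the group, e.g., \cite{Li,Hyp}, and irrational values occur for manifolds when the torsion is unbounded \cite{Au}. Our main result replaces hypotheses about the group by the complex geometry of $X$.

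\begin{theorem}\label{main}
Let $\wt X\to X$ be a generically large Galois cover, and assume that the finite subgroups of $\G$ have bounded order. Then
$$b_k(X)\in \ZG \quad\text{for all } k\leq 3.$$
If $n\leq 4$, this holds for all $k$.
\end{theorem}

\begin{corollary}{\rm (integrality)}
All $L^2$-Betti numbers of a generically large cover of a projective fourfold with torsion-free deck group are integers.
\end{corollary}

The proof has two parts. The first, which needs no assumption on torsion, places the cohomology just below the middle degree on divisors. We write $\HH^k$ for reduced $L^2$-cohomology.

\begin{theorem}\label{support}
Let $\wt X\to X$ be generically large, with $n\geq 2$. If a class in $\HH^{n+1}(X)$ pulls back to zero on every smooth projective variety of dimension $<n$ mapping to $X$, then it is zero. Equivalently, the Gysin images from resolutions of divisors span a dense subspace of $\HH^{n-1}(X)$.
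\end{theorem}

This alone says nothing about rationality. The dimension of the span is the rank of an operator built from the intersection pattern of the divisors in $\wt X$, and that pattern may be an infinite connected graph. Such infinite chains cannot be contracted. They cannot be ruled out by appeal to the Shafarevich conjecture either, since it fails in general \cite{OA} and does not concern arbitrary deck groups. The second part, which is the heart of the paper, deals with them directly.

\begin{theorem}\label{relations}
Let $X$ be a threefold, and let $\G$ be as in Theorem \ref{main}. Let $D=\bigcup D_i\subset X$ be a simple normal crossing divisor. For $k=0,1$, the kernel of the Gysin map
$$G:\bigoplus_i\HH^k(D_i)\longrightarrow \HH^{k+2}(X)$$
has $\G$-dimension in $\ZG$.
\end{theorem}

More precisely, we show that the kernel is an orthogonal sum of two kinds of modules. Those of the first kind consist of relations among finitely many compact components. Those of the second kind are spaces of $L^2$ one-forms on Riemann surfaces, whose dimensions are orbifold Euler characteristics.

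These results fall short of the Atiyah conjecture for all projective manifolds. We do not treat degrees $k\geq 4$ when $n\geq 5$, nor covers that are not generically large.

\medskip

Let us indicate the sources of our methods. The $L^2$ Hodge theory of K\"ahler covers is due to Gromov \cite{Gr}, and its mixed version to Dingoyan \cite{Di}. The structure of $L^2$ one-forms goes back to Gromov and to Arapura--Bressler--Ramachandran \cite{ABR}. The use of $L^2$ sections on generically large covers follows Koll\'ar \cite{Ko} and Takayama \cite{Ta}. Lemma \ref{noncompact} is in the spirit of Nori \cite{No} and Napier--Ramachandran \cite{NR}. The proof of Theorem \ref{relations} adapts Zariski's lemma on fibers and the Castelnuovo--Severi inequality. The proof of Theorem \ref{support} takes place near the diagonal of $X\times X$. It borrows the differentiation argument of \cite{EKL} and the subadditivity argument of \cite{DEL}. A different diagonal argument, in characteristic two, gives $L^2$ vanishing theorems in \cite{Ch}. For sign results on varieties with large linear representations, see \cite{DW}.

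\medskip

The paper is organized as follows. Section \ref{pre} collects the facts on $L^2$-cohomology and $L^2$ sections that we need. In Section \ref{red} we deduce Theorem \ref{main} from Theorems \ref{support} and \ref{relations}. Section \ref{rel} proves Theorem \ref{relations}. Section \ref{diag} proves Theorem \ref{support}, and is independent of Sections \ref{red} and \ref{rel}.

%=====================================
\section{Preliminaries}\label{pre}

From now on the cover is generically large, so $\G$ is infinite. This property passes to blow-ups and to very general hyperplane sections.

\subsection{$L^2$-cohomology}
For a smooth projective variety $Y$ mapping to $X$, put $\wt Y=Y\times_X\wt X$. Let $\HH^k(Y)$ be its reduced $L^2$-cohomology, which we identify with the space of $L^2$ harmonic forms, and put $b_k(Y)=\dim_\G\HH^k(Y)$. The following facts are standard, see \cite{Gr,Lu}.

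\begin{enumerate}
\item[(F1)] The Hodge and Lefschetz decompositions and the Hodge--Riemann relations hold. Pull-backs and Gysin maps are bounded, and are adjoint under Poincar\'e duality. Moreover $\chi(Y)=\sum(-1)^kb_k(Y)$.
\item[(F2)] Let $Y\subset W$ be a smooth ample divisor. Restriction from $\HH^k(W)$ is injective for $k\leq\dim Y$, and has dense image for $k<\dim Y$. Dually, the Gysin map is injective on $\HH^k(Y)$ for $k>\dim Y$.
\item[(F3)] Pull-back by a surjective morphism is injective, and the usual formula for a smooth blow-up holds. In particular, a class vanishing on the exceptional divisor is a pull-back.
\end{enumerate}

Put $M_Y=(\wt X\times\wt Y)/\G$. It covers $X\times Y$, and the graph of $\wt Y\to\wt X$ gives a compact submanifold $\Delta_Y\cong Y$. We write $M=M_X$ and $\Delta=\Delta_X$.

An $L^2$ harmonic form or holomorphic section $\sigma$ on $\wt X$ is {\it $\G$-bounded} if $\|\sum_gc_g\,g^*\sigma\|\leq C_\sigma\|c\|_{\ell^2}$. Such vectors are dense in every Hilbert $\G$-module. For an $L^2$ form or section $v$ on $\wt Y$, the sum
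\begin{equation}\label{box}
\sigma\boxtimes_\G v=\sum_g g^*\sigma\boxtimes g^*v
\end{equation}
then descends to $M_Y$ and has norm at most $C_\sigma\|v\|$.

\subsection{Riemann surfaces}
Let $\G$ act properly and cocompactly on a disjoint union $C$ of noncompact Riemann surfaces. Then $\HH^0(C)=\HH^2(C)=0$. So $b_1(C)$ is minus the orbifold Euler characteristic of $C/\G$, which is a signed sum of inverses of orders of stabilizers. For bounded torsion this gives
\begin{equation}\label{orb}
b_1(C)=2\dim_\G\HH^{1,0}(C)\in\ZG .
\end{equation}

Let $T$ be a $\G$-invariant, $\G$-cocompact $\R$-divisor on $C\times C$. It acts on $\HH^1(C)$, and
\begin{equation}\label{lef}
\tr_\G\big(T\,|\,\HH^1(C)\big)=-T\cdot\Delta_C ,
\end{equation}
where $\Delta_C$ is the diagonal and the intersection number is taken on the orbifold $(C\times C)/\G$. Indeed, by the K\"unneth formula the $L^2$ harmonic $2$-forms on this orbifold are the kernels of Hilbert--Schmidt $\G$-operators on $\HH^1(C)$. The harmonic projection of $T$ is the kernel of the action of $T$. Integrating it over $\Delta_C$ gives the usual Lefschetz formula, with no contribution from degrees $0$ and $2$.

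By \cite{Ca} and \cite[Theorem 4.1]{Ko}, a smooth projective variety mapping to $X$ has an almost holomorphic fibration whose very general fibers are its maximal $\G$-finite subvarieties. The dimension of the base is the {\it $\G$-dimension}.

\begin{lemma}\label{fibered}
Let $S$ be a surface of $\G$-dimension one. There is a proper equivariant holomorphic map $\wt S\to C$ with connected fibers, with $C$ as above, which induces an isomorphism $\HH^{1,0}(C)\cong\HH^{1,0}(S)$.
\end{lemma}

\begin{proof}
The fibration is a morphism to a curve. Consider the preimage of a small disc around any point. The image of its fundamental group in $\G$ is an extension of a cyclic group by the finite image of a general fiber. The cyclic group is finite, because a loop around a fiber component of multiplicity $m$ is null-homotopic and maps to $m$ times the generator. Hence the fibers lift to compact curves, and Stein factorization gives $C$.

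An $L^2$ holomorphic $1$-form is closed, so its class on the smooth fibers is locally constant, and so is its norm on them. Since the components of $C$ have infinite area, this norm is zero. Therefore the form is pulled back from $C$. The two $L^2$ norms are comparable.
\end{proof}

\subsection{Holomorphic sections}
Fix a very ample line bundle $L$ on $X$ with K\"ahler curvature form $\omega$. We take it so positive that $T_X\otimes L$ is globally generated, and that $L\otimes K_X^{-1}$ is the product of an ample bundle and the $(2n+2)$-nd power of a very ample one. We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

H\"ormander's estimates \cite{De} hold on the complete K\"ahler manifolds $\wt X$ and $M$. They show that the $L^2$ sections of $L^a$ on $\wt X$, and of $L^a\boxtimes L^c$ on $M$, have Bergman function bounded above and below for all $a,c\geq1$. They also provide an $L^2$ section of $L$ that is nonzero at a given point of $\wt X$ and vanishes on the rest of its orbit.

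\begin{lemma}\label{compact}
A closed subspace of finite codimension in one of these spaces of sections has compact base locus. Away from a neighborhood of the base locus, the logarithm of its Bergman function is bounded, with bounded derivatives.
\end{lemma}

\begin{proof}
Its Bergman function differs from the full one by a finite sum $\sum|s_i|^2$ of squares of $L^2$ sections. This sum tends to zero at infinity.
\end{proof}

\begin{lemma}\label{noncompact}
Let $S\subset\wt X$ be a noncompact irreducible closed analytic surface, and let $S'\to S$ be a resolution. Every compactly supported $\R$-divisor on $S'$ has nonpositive self-intersection.
\end{lemma}

\begin{proof}
Otherwise the Perron--Frobenius theorem gives a nonzero effective compact divisor $P$ with $P\cdot E>0$ for each of its components $E$. If an $L^2$ section $s$ of $L$ is nonzero on $S$, then $L\cdot P\geq\sum_E\ord_E(s)\,(E\cdot P)$. So the sections vanishing to high order along $P$ vanish on $S$. They form a subspace of finite codimension, which contradicts Lemma \ref{compact}.
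\end{proof}

\begin{lemma}\label{jets}
Let $x\neq y$ be points of $\wt X$ lying on no positive-dimensional compact subvariety. Then the $L^2$ sections of $L^2$ generate jets of every order at $x$ and $y$ simultaneously.
\end{lemma}

\begin{proof}
The sections of $L$ vanishing to order $r+n$ at both points have compact base locus, so $x$ and $y$ are isolated in it. Apply H\"ormander's theorem with the logarithm of their Bergman function as weight. The weight is bounded above, and its multiplier ideal lies in the $(r+1)$-st power of the maximal ideal at $x$ and at $y$.
\end{proof}

%=====================================
\section{$L^2$-Betti numbers. Proof of the main theorem}\label{red}

We assume Theorem \ref{support} in this section and the next one.

\begin{lemma}\label{bone}
If $n\geq2$, then $b_1(X)=0$. If the torsion of $\G$ is bounded, then $b_0(Y)$ and $b_1(Y)$ lie in $\ZG$ for every smooth projective $Y$ mapping to $X$.
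\end{lemma}

\begin{proof}
By (F2) we may assume $n=2$ and $\dim Y\leq2$. A class in $\HH^3(X)$ vanishes on curves, so $\HH^3(X)=0$ by Theorem \ref{support}, and $b_1(X)=0$ by duality.

Now let $Y$ be connected. If its fundamental group has finite image $H$, its $L^2$-Betti numbers are those of a compact cover divided by $|H|$. Otherwise $b_0(Y)=0$. For a curve, or a surface of $\G$-dimension one, use \eqref{orb} and Lemma \ref{fibered}. For a surface of $\G$-dimension two, $b_1(Y)=0$ by the first assertion, applied to a component of $\wt Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to treat $b_k(X)$ for $k=2,3$ and $k<n$. The remaining assertions then follow from Lemma \ref{bone}, duality, and the formula for $\chi(X)$. By (F2) we may assume $n=k+1$.

Let $X'\to X$ be a sequence of smooth blow-ups, and let $D=\bigcup D_i\subset X'$ be a simple normal crossing divisor containing all exceptional divisors. Let $\mathcal N(D)\subset\HH^{n+1}(X')$ consist of the classes vanishing on every $D_i$. By duality,
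$$\dim_\G\mathcal N(D)=b_k(X')-\sum_ib_{k-2}(D_i)+\dim_\G\ker\Big(G:\bigoplus\HH^{k-2}(D_i)\to\HH^k(X')\Big).$$
By Lemma \ref{bone} and the blow-up formula, $b_k(X')-b_k(X)$ and all $b_{k-2}(D_i)$ lie in $\ZG$.

For $k=2$, the last term lies in $\ZG$ by Theorem \ref{relations}. For $k=3$, choose a very general hyperplane section $X_3\subset X'$. By (F2), $\HH^3(X')$ injects into $\HH^3(X_3)$, and $\HH^1(D_i)\to\HH^1(D_i\cap X_3)$ is injective with dense image. So the kernel has the same dimension as the one for $(X_3,D\cap X_3)$, and Theorem \ref{relations} applies again. Thus
$$\dim_\G\mathcal N(D)\in b_k(X)+\ZG .$$

By (F3), applied to one blow-up at a time, $\mathcal N(D)$ is pulled back from a submodule of $\HH^{n+1}(X)$. Also by (F3), its elements vanish on every variety mapping into a divisor of $X$ whose strict transform lies in $D$. As $(X',D)$ varies, these submodules therefore form a downward directed family. Their intersection is zero by Theorem \ref{support}, so their dimensions have infimum zero. Since $\ZG$ is closed in $\R$, it contains $b_k(X)$.
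\end{proof}

%=====================================
\section{Chains of divisors. Proof of Theorem \ref{relations}}\label{rel}

In this section $n=3$ and the torsion of $\G$ is bounded.

\subsection{Compact surfaces}
The cover $\wt X$ contains only countably many compact irreducible surfaces $D_\alpha$. Call two of them adjacent if they meet. A {\it chain} is a connected component of the resulting graph.

Fix finitely many $\G$-orbits of such surfaces. On the corresponding $\ell^2$-space, the matrix
$$I_{\alpha\beta}=D_\alpha\cdot D_\beta\cdot\omega$$
defines a bounded operator. All of $\HH^2(X)$ is primitive, since $\HH^0(X)=0$. So the Hodge--Riemann relations give $I\leq0$, and $Ix=0$ if and only if $\sum x_\alpha[D_\alpha]=0$ in $\HH^2(X)$.

\begin{lemma}\label{chains}
The kernel of $I$ is an orthogonal sum of lines, each supported on a different finite chain. The infinite chains contain only finitely many $\G$-orbits of surfaces.
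\end{lemma}

\begin{proof}
Let $x$ be a real null vector. The off-diagonal entries of $I$ are nonnegative, so $|x|$ is null too. The class $\sum|x_\alpha|[D_\alpha]$ is then zero, but it has positive intersection with any compact surface that is adjacent to the support of $x$ and outside it. Hence the support is a union of chains, and the restriction of $x$ to each of them is null.

A nonzero null vector on a chain vanishes nowhere on it, so these vectors span a line. The line is invariant under the stabilizer of the chain, which acts properly and with finitely many orbits. Thus the chain is finite.

It follows that $N$ orbits lying in infinite chains span a submodule of $\HH^2(X)$ of dimension at least $N/\ell$. This bounds $N$.
\end{proof}

Only compact components contribute to $\HH^0(D_i)$. So Lemma \ref{chains} proves Theorem \ref{relations} for $k=0$.

\subsection{The form on one-forms}
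Let $\RR$ be the kernel of $G$ on $\bigoplus\HH^{1,0}(D_i)$. We must show that $2\dim_\G\RR\in\ZG$. Write an element of the source as $a=(a_\alpha)$, where $\alpha$ runs over the connected components $D_\alpha$ of the $\wt D_i$. Put
$$N(a)=\int_{\wt X}i\,Ga\wedge\overline{Ga}=\sum_\alpha\int_{D_\alpha}c_1(\OO(D_\alpha))\wedge i\,a_\alpha\wedge\bar a_\alpha+\sum_{\alpha\neq\beta}\int_{D_\alpha\cap D_\beta}i\,a_\alpha\wedge\bar a_\beta .$$
By Lemma \ref{bone}, $\HH^5(X)=0$, so $Ga$ is primitive. Hence $N\leq0$, and $\RR$ is the null space of $N$.

Components of $\G$-dimension two carry no $L^2$ one-forms. The others are either compact or {\it fibered} over a noncompact Riemann surface, as in Lemma \ref{fibered}. A compact curve in a fibered component lies in a fiber, so the $L^2$ one-forms of that component vanish on it. Therefore $N$ has no cross terms between the two types, and
$$\RR=\RR_c\oplus\RR_f .$$
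We treat the two summands in turn.

\subsection{Compact components}
The form $N$ splits over the chains. A finite chain, together with its translates, contributes to $\RR_c$ a module induced from a finite-dimensional representation of a finite group. Its dimension lies in $\ZG$.

So fix an infinite chain $\VV$, with stabilizer $H$. It may contain surfaces that are not components of $\wt D$. By Lemma \ref{chains}, it is locally finite, has finitely many $H$-orbits, and $I$ is injective on $\ell^2(\VV)$. For a function $h$ on $\VV$ we write $hD=\sum h_\alpha D_\alpha$. Intersection numbers on a singular $D_\alpha$ are computed on a resolution.

\begin{lemma}\label{A}
There is a function $A:\VV\to(0,1]$ with the following properties.
\begin{enumerate}
\item For each $\alpha$, the class $\theta_\alpha=-AD|_{D_\alpha}$ has nonnegative intersection with all nef classes on $D_\alpha$.
\item For each finitely supported $h$, we have $\sum_\alpha A_\alpha\,(hD|_{D_\alpha})^2\geq0$.
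\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\alpha_0\in\VV$. The $L^2$ sections of $L$ vanishing to order $k$ along $D_{\alpha_0}$ have compact base locus. By Baire's theorem, one of them, $s_k$, vanishes identically on only finitely many $D_\alpha$. Let $m_k\geq k$ be the largest of the orders $\ord_{D_\alpha}(s_k)$ for $\alpha\in\VV$, and put $A^k_\alpha=\ord_{D_\alpha}(s_k)/m_k$. After translating by $H$ and passing to a subsequence, we may assume that the value $1$ is taken at a fixed vertex and that $A^k\to A$ pointwise.

The divisor $Y_k=\operatorname{div}(s_k)-m_kA^kD$ is effective and contains no surface of $\VV$. So $L/m_k-A^kD$ is effective on each $D_\alpha$, and (1) follows. Testing (1) against $\omega$ gives
\begin{equation}\label{harnack}
\sum_{\beta\neq\alpha}I_{\alpha\beta}A_\beta\leq-I_{\alpha\alpha}A_\alpha .
\end{equation}
Hence $A>0$ everywhere.

A component of $Y_k$ that meets a surface of $\VV$ is noncompact, by the definition of a chain. So $(hD)^2\cdot Y_k\leq0$ by Lemma \ref{noncompact}. Dividing by $m_k$ and letting $k\to\infty$ gives (2).
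\end{proof}

Let $a$ be supported on the components of $\wt D$ that belong to $\VV$, and put $\gamma_\alpha=i\,a_\alpha\wedge\bar a_\alpha$, a nef class. Let $\theta'_\alpha$ be $\theta_\alpha$ plus the sum of the classes $A_\beta D_\beta|_{D_\alpha}$ over those $\beta\in\VV$ that are not components of $\wt D$. Substituting for $c_1(\OO(D_\alpha))$ in the formula for $N$, we get
$$N(a)=-\sum_\alpha\frac{\theta'_\alpha\cdot\gamma_\alpha}{A_\alpha}-\sum_{\{\alpha,\beta\}}A_\alpha A_\beta\,\Big\|\frac{a_\alpha}{A_\alpha}-\frac{a_\beta}{A_\beta}\Big\|^2_{D_\alpha\cap D_\beta}.$$
The sums converge, since \eqref{harnack} bounds the ratios $A_\beta/A_\alpha$ for adjacent vertices. All terms have the same sign. So every $a\in\RR_c$ satisfies
\begin{equation}\label{parallel}
\frac{a_\alpha}{A_\alpha}=\frac{a_\beta}{A_\beta}\ \text{ on }D_\alpha\cap D_\beta,\qquad\theta_\alpha\cdot\gamma_\alpha=0,
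\end{equation}
and also $D_\beta\cdot\gamma_\alpha=0$ whenever $\beta\in\VV$ is not a component of $\wt D$.

Call a component of a double curve {\it active} if some element of $\RR_c$ is nonzero on it. Let $\SC$ be a connected component of the graph whose vertices are the components of $\wt D$ in $\VV$ and whose edges are the active curves. Cross terms along inactive curves vanish on $\RR_c$. Hence the part of $\RR_c$ supported on $\VV$ is the orthogonal sum of the spaces $\RR_\SC$ of relations supported on the various $\SC$.

\begin{proposition}\label{finite}
If $\SC$ is infinite, then $\RR_\SC=0$. Consequently $\dim_\G\RR_c\in\ZG$.
\end{proposition}

\begin{proof}
The stabilizer $H_\SC$ is infinite and has finitely many orbits on $\SC$. By \eqref{parallel}, the ratio $A_\beta/A_\alpha$ along an active curve is determined by $\RR_c$. The translates of $A$ also satisfy Lemma \ref{A}, so $H_\SC$ multiplies $A|_\SC$ by a positive character. Since $A$ is bounded, the character is trivial. Thus $A$ is bounded below on $\SC$.

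Take $a,a'\in\RR_\SC$, and put
$$g_\alpha=A_\alpha^{-2}\big(i\,a_\alpha\wedge\bar a_\alpha+i\,a'_\alpha\wedge\bar a'_\alpha\big)\quad(\alpha\in\SC),$$
with $g_\alpha=0$ for the other $\alpha\in\VV$. This is a summable family of nef classes. By \eqref{parallel} and the line following it, $g_\alpha\cdot D_\beta=g_\beta\cdot D_\alpha$ for all $\alpha\neq\beta$. Therefore, for every $\beta\in\VV$,
$$\sum_\alpha A_\alpha\,g_\alpha\cdot D_\beta=-\theta_\beta\cdot g_\beta=0 .$$

Let $h$ be finitely supported. Apply the Hodge index theorem on $D_\alpha$ to $g_\alpha+hD|_{D_\alpha}$, multiply by $A_\alpha\leq1$, and sum over $\VV$. The mixed terms cancel by the last identity, and we obtain
$$\sum_\alpha A_\alpha\,g_\alpha^2+\sum_\alpha A_\alpha\,(hD|_{D_\alpha})^2\leq C\sum_\alpha\big(g_\alpha\cdot\omega+(Ih)_\alpha\big)^2 .$$
The second sum on the left is nonnegative by Lemma \ref{A}. The right side can be made arbitrarily small, because $I$ is self-adjoint and injective, and hence has dense range. So $g_\alpha^2=0$, that is, $a_\alpha\wedge a'_\alpha=0$ for all $\alpha$.

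Let $W_\alpha$ be the image of $\RR_\SC$ in $H^{1,0}(D_\alpha)$. By the Castelnuovo--de Franchis theorem, either $\dim W_\alpha\leq1$ or $W_\alpha$ is pulled back by a map onto a curve. In both cases, the restriction of $W_\alpha$ to an active curve is injective. By \eqref{parallel}, an element of $\RR_\SC$ is therefore determined by its value at one vertex. So $\RR_\SC$ is a finite-dimensional space of square-summable families that is invariant under the infinite group $H_\SC$. It must be zero.

Only finite $\SC$ remain. Each orbit of them contributes $\dim\RR_\SC/|H_\SC|$.
\end{proof}

\subsection{Fibered components}
Let $D_\beta\to C_\beta$ be the fibered components, and put $\CC=\bigsqcup C_\beta$. Write $F_v$ for the fiber over $v\in\CC$, and put $n_\beta=D_\beta\cdot F_v$ for $v\in C_\beta$.

A noncompact component $\Sigma$ of $D_\beta\cap D_{\beta'}$ is finite over both $C_\beta$ and $C_{\beta'}$. So it defines a correspondence between them. Identifying the one-forms on fibered components with $\HH^{1,0}(\CC)$, the form $N$ is given by the self-adjoint correspondence
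$$T=\sum_\beta n_\beta\,\Delta_{C_\beta}+\sum_\Sigma(\Sigma+{}^t\Sigma).$$
Choose $K$ large and put $\Pi=\Delta_\CC+T/K$. This is an effective $\R$-divisor, and it acts on $\HH^1(\CC)$ with spectrum in $[0,1]$.

The curves $\Sigma$ generate an equivalence relation on $\CC$ with countable classes. We discard the countably many classes that contain a point $v$ of one of the following kinds:
\begin{itemize}
\item $F_v$ is singular, passes through a triple point of $\wt D$, or is not transverse to a double curve;
\item $F_v$ lies in a compact surface;
\item $(v,v)$ lies on a non-diagonal component of some power $\Pi^k$.
\end{itemize}
The remaining classes are called {\it good}. On a good class consider the symmetric matrix
$$J_{vv}=n_\beta\quad(v\in C_\beta),\qquad J_{vv'}=\#(F_v\cap F_{v'})\quad(v\neq v').$$

\begin{lemma}\label{J}
The matrix $J$ is negative semi-definite.
\end{lemma}

\begin{proof}
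Otherwise there are a finite connected set $\SC$ in the class and positive integers $x_v$, $v\in\SC$, with $\sum_{v'\in\SC}J_{vv'}x_{v'}>0$ for all $v\in\SC$. Put $F=\bigcup_{v\in\SC}F_v$. On a neighborhood of $F$, let $B$ be the divisor in which the branch of $\wt D$ containing $F_v$ has coefficient $x_v$. Then $B\cdot F_v>0$ for all $v\in\SC$.

Take $e\geq\max x_v$, and let $\mu$ be the normalized blow-up of $\wt X$ along the ideal $\mathfrak c=\OO(-B)+I_F^e$. Write $\mu^*\mathfrak c=\OO(-E)$ and $B'=\mu^*B-E$. In suitable local coordinates, $\mathfrak c$ has the same integral closure as $(u^e,z_1^{x_1})$ or $(u^e,z_1^{x_1}z_2^{x_2})$. Hence there is exactly one exceptional prime divisor $E_v$ over each $F_v$, and there are no others.

The cycle $B'\cdot E_v$ is a positive multiple $c_v\sigma_v$ of the copy $\sigma_v$ of $F_v$ in the strict transform of $D_\beta$. Near $\sigma_v$, the divisor $E$ restricts on that strict transform to $eF_v$, so $E\cdot\sigma_v=0$. Since $(\mu^*B)^2\cdot E_v=0$, we find
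$$E^2\cdot E_v=(\mu^*B-B')^2\cdot E_v=-c_v\,B\cdot F_v<0 .$$

Let $s$ be a nonzero $L^2$ section of $L$ lying in $\mathfrak c^k$. Write $\mu^*\operatorname{div}(s)=\sum k_vE_v+Y$, where $Y$ has no exceptional component, so that $k_v\geq k$. For large $k$,
$$E^2\cdot Y=E^2\cdot\mu^*L-\sum_vk_v\,E^2\cdot E_v>0 .$$
So $E^2\cdot S>0$ for some component $S$ of $Y$. By Lemma \ref{noncompact}, $\mu(S)$ is compact. It contains some $F_v$, for otherwise $E|_S$ would be contracted to points and would have nonpositive square. This is impossible in a good class.
\end{proof}

\begin{proposition}\label{fib}
We have $2\dim_\G\RR_f\in\ZG$.
\end{proposition}

\begin{proof}
Let $\mu_k(\beta)$ be the multiplicity of $\Delta_{C_\beta}$ in $\Pi^k$. For a good point $v\in C_\beta$ it equals the $(v,v)$ entry of $(1+J/K)^k$. By Lemma \ref{J}, and for $K$ large, this matrix has spectrum in $[0,1]$. So $\mu_k(\beta)$ converges to a limit $\mu(\beta)$, which is the $(v,v)$ entry of the orthogonal projection onto the $\ell^2$ kernel of $J$.

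Group the curves $C_\beta$ into {\it systems}, namely the connected components of the graph whose edges are the $\Sigma$. The operator $T$ preserves each system, and each class in a system meets all of its curves. As in Lemma \ref{chains}, the kernel of $J$ on a good class is either zero or spanned by a positive unit vector $x$. In the second case $x_v^2=\mu(\beta)$ for $v\in C_\beta$. So on a given system, $\mu$ is either identically zero or everywhere positive.

Consider first the union of the systems on which $\mu=0$. The non-diagonal components of $\Pi^k$ meet the diagonal nonnegatively. Hence \eqref{lef} gives
$$\tr_\G\big(\Pi^k\,|\,\HH^1\big)\leq\sum_\beta\mu_k(\beta)\,b_1(\G C_\beta),$$
where $\beta$ runs over the finitely many orbits of curves in this union. The right side tends to zero. The left side tends to the dimension of the kernel of $T$. So these systems carry no relations.

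Now consider a system on which $\mu>0$. The function $\mu$ is $\G$-invariant, so it takes finitely many values. Since $\sum x_v^2=1$, the good classes have bounded cardinality. They are therefore the general fibers of the support of a fixed power $\Pi^k$. Sending a point to its class defines a finite holomorphic map from each $C_\beta$ to a symmetric power of $\CC$. All curves of the system have the same image. Let $C$ be its normalization. It is noncompact, and the stabilizer of the system acts on it properly and cocompactly.

In a local coordinate $u$ on $C$, write a form $a$ as $f_v\,du$ at the points $v$ of a class. Then
$$N(a)=\int_C\langle Jf,f\rangle\,i\,du\wedge d\bar u .$$
This vanishes exactly when $f$ is proportional to $x$ at almost every point, that is, when $a|_{C_\beta}$ is $\sqrt{\mu(\beta)}$ times the pull-back of a single holomorphic form on $C$. So the relations on the system form a copy of $\HH^{1,0}(C)$. We conclude by \eqref{orb}.
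\end{proof}

Propositions \ref{finite} and \ref{fib} complete the proof of Theorem \ref{relations}. \qed

%=====================================
\section{The diagonal. Proof of Theorem \ref{support}}\label{diag}

We first construct a potential on $M$ that is singular along $\Delta$ and uses arbitrarily little curvature from the first factor. We then show that a nonzero class as in Theorem \ref{support} would violate the Hodge--Riemann relations on a resolution of this potential. We denote by $\omega_1,\omega_2$ the two pull-backs of $\omega$ to $M$, and by $p_1,p_2$ the projections to $X$.

\subsection{A potential with a pole on the diagonal}

\begin{proposition}\label{potential}
There are constants $C_0\geq1$ and $C_1$ with the following property. For arbitrarily small $t>0$, there are an ideal $\mathfrak a\subset\OO_M$ with compact cosupport, a number $\lambda>0$, and a function $\varphi$ with singularities $\lambda\log|\mathfrak a|^2$, such that, with $\theta_1=t\omega_1+C_0\omega_2$:
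\begin{enumerate}
\item $\theta_1+3dd^c\varphi\geq0$, and $\varphi$ is bounded with bounded derivatives at infinity.
\item The cosupport of $\mathfrak a$ lies in $\Delta\cup p_2^{-1}(Z)$ for some divisor $Z\subset X$, and $\lambda\ord_\Delta\mathfrak a\geq1/4$.
\item On a log resolution, let $R$ be $\lambda$ times the divisor of $\mathfrak a$. Then
$$R\cdot\theta_1^{\,i}\cdot(\theta_1-3R)^{2n-1-i}\leq C_1\qquad(0\leq i\leq 2n-1).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an integer $A$ with $(1+2/A)^n<1+2^{-n}$, and let $r$ be large. Put $\LL=L^2\boxtimes L^{(A+2)r}$. Let $S_p$ be the space of $L^2$ sections of $\LL^p$ on $M$ vanishing to order $pr$ along $\Delta$.

Let $\rho(k)=\binom{n+k-1}{n}$ be the number of monomials of degree $<k$. Since $T_X\otimes L$ is globally generated, $\Omega_X^1$ embeds in $L^{\oplus n}$. Hence vanishing to order $k$ along $\Delta$ imposes at most
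\begin{equation}\label{count}
\rho(k)\,h^0(X,L^{a+c+k})
\end{equation}
conditions on the sections of $L^a\boxtimes L^c$. In particular $S_1$ has compact base locus.

\smallskip
\noindent{\it Step 1. For large $r$, the only component of the base locus of $S_1$ that dominates $X$ under $p_2$ is $\Delta$.}

Let $W\neq\Delta$ be a compact irreducible subvariety with $p_2(W)=X$. The fibers of $p_1|_W$ are compact subvarieties of the second copy of $\wt X$, and their images sweep out $X$. By generic largeness, the general one is finite. So $\dim W=n$, and $W$ is generically finite and dominant over both factors.

Let $S'$ be the space of $L^2$ sections of $L^2\boxtimes L^{Ar}$ vanishing to order $2r$ along $\Delta$. We claim that some element of $S'$ has multiplicity $<r$ along $W$. Suppose not. Take a very general point $y\in X$, and identify $p_2^{-1}(y)$ with $\wt X$. Let $\tilde y$ and $x$ be points where this fiber meets $\Delta$ and $W$.

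By Lemma \ref{jets}, there are $\rho(2r)+\rho(r)$ sections of $L^2$ on $\wt X$ with independent jets of order $<2r$ at $\tilde y$ and $<r$ at $x$. We may take them $\G$-bounded. Apply \eqref{box}, with $v$ a section of $L$ that vanishes on the orbit of $\tilde y$ except at $\tilde y$. This extends them to sections $s_i$ of $L^2\boxtimes L$ on $M$. The jets remain independent on nearby fibers. So a sum $\sum\tau_is_i$ with $\tau_i\in H^0(X,L^{Ar-1})$ lies in $S'$ only if all $\tau_i$ vanish. Comparing with \eqref{count}, we get
$$\big(\rho(2r)+\rho(r)\big)\,h^0(L^{Ar-1})\leq\rho(2r)\,h^0(L^{2+(A+2)r}).$$
By the choice of $A$, this fails for all large $r$, independently of $W$. The claim follows.

For $\xi\in H^0(T_X\otimes L)$ and $\tau\in H^0(L)$, the formula $s\mapsto\tau^{c+1}\xi(s/\tau^c)$ defines a holomorphic first-order operator from $L^c$ to $L^{c+2}$. Let these operators act in the second variable. They preserve square integrability, and lower the order along $\Delta$ by at most one. The fibers of $p_1$ are generically transverse to $W$. So fewer than $r$ such operators turn the section just found into one that is nonzero on $W$. Multiplying by a section of a power of $L$, we obtain an element of $S_1$ that is nonzero on $W$.

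\smallskip
\noindent{\it Step 2. The potential.}

The base ideals $\mathfrak b_p$ of the $S_p$ form a graded system, cosupported in the base locus of $S_1$. Let $\mathfrak a=\mathcal J(\frac1p\mathfrak b_p)$, for $p$ large and divisible, be its asymptotic multiplier ideal. Then $\mathfrak a\subset I_\Delta^{r-n+1}$, and $\mathfrak b_p\subset\mathfrak a^p$ for all $p$ by subadditivity \cite{DEL}.

The sheaf $\LL^2\otimes\mathfrak a$ is generated by its $L^2$ sections. This is Siu's uniform global generation theorem \cite{Si,De}. Its proof uses only H\"ormander's and Skoda's estimates, so it applies on $M$. Let $B$ be the Bergman function of these sections, and put
$$\varphi=\frac1{3r}\log B,\qquad t=\frac4r,\qquad C_0=2(A+2).$$
Then $r\theta_1$ is the curvature of $\LL^2$. Properties (1) and (2) follow from Lemma \ref{compact} and Step 1, once $r\geq4n$.

\smallskip
\noindent{\it Step 3. The numerical bound.}

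Let $\mu:\wh M\to M$ be a log resolution of $\mathfrak a$, with $\mu^*\mathfrak a=\OO(-E)$. Put $P=\mu^*\LL^2$, so that $P$ and $P-E$ are semi-positive. All the numbers $E\cdot P^i\cdot(P-E)^{2n-1-i}$ are nonnegative. It suffices to show that their sum $\nu$ is $O(r^{2n})$.

Choose a bundle $Q=l_0P-E'$, with $E'$ effective and supported on $E$, such that $Q-E''-K_{\wh M}$ is uniformly positive for all $0\leq E''\leq2E$. Pass from $0$ to $lE$ by adding one prime divisor at a time, going through each multiple $kE$. Suppose that a step adds $F$ to the divisor $E_*$ reached so far. By H\"ormander's theorem, the $L^2$ sections of $lP+Q-E_*$ surject onto the sections of this bundle on the compact manifold $F$. By Kodaira vanishing and Riemann--Roch on the divisors $F$, the total codimension over all steps is
$$\frac{l^{2n}}{(2n-1)!}\int_0^1E\cdot(P-sE)^{2n-1}ds+O(l^{2n-1})=\frac{\nu\,l^{2n}}{(2n)!}+O(l^{2n-1}).$$
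The elements of $S_{2(l+l_0)}$ vanish along $2(l+l_0)E$. For large $l$ they therefore lie in the last term of this filtration. On the other hand, \eqref{count} gives $\codim S_{2(l+l_0)}\leq C(lr)^{2n}$, with $C$ depending only on $X$, $L$ and $A$. Letting $l\to\infty$ gives $\nu=O(r^{2n})$.
\end{proof}

\subsection{The test class}
Put $j=n-1$. Let $\beta\in\HH^{n+1}(X)$ satisfy the hypothesis of Theorem \ref{support}, and suppose $\beta\neq0$. We may assume that $\beta$ has pure Hodge type. It vanishes on a hyperplane section, so $\omega\wedge\beta=0$. Hence there is a primitive, $\G$-bounded harmonic form $\alpha\in\HH^j(X)$ of complementary type with
$$b=\int_{\wt X}\alpha\wedge\beta\neq0 .$$
Below, $\lesssim$ and $O(\cdot)$ involve constants that depend only on $X$, $L$, $\alpha$ and $\beta$.

Take $t$, $\varphi$ and $Z$ from Proposition \ref{potential}. Let $X'\to X$ be a modification on which the preimage $\bigcup Z_i$ of $Z$ has simple normal crossings. Let $\omega_\varepsilon=\omega+\varepsilon\omega'$, where $\omega'$ is a K\"ahler form in an ample class on $X'$ and $\varepsilon$ is a small positive rational number. Let $Y\subset X'$ be a general very ample divisor of class $m[\omega_\varepsilon]$. It has dimension $j$.

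By hard Lefschetz on $X'$, write $\beta=\omega_\varepsilon\alpha'$ in cohomology. Let $\beta_Y\in\HH^j(Y)$ be the harmonic representative of $\alpha'|_Y$. It has the following properties.

\begin{enumerate}[(a)]
\item {\it $\beta_Y$ is primitive and vanishes on each $Y\cap Z_i$.} Indeed, the Gysin images of $\omega_\varepsilon\beta_Y$ in $X'$ and of $\beta_Y|_{Y\cap Z_i}$ in $Z_i$ are $m\omega_\varepsilon\beta=0$ and $m\beta|_{Z_i}=0$. Both Gysin maps are injective by (F2).
\item {\it $\int_{\wt Y}\alpha\wedge\beta_Y=mb$.}
\item {\it $\|\beta_Y\|^2\lesssim m$ for small $\varepsilon$.} By the Hodge--Riemann relations, $\|\beta_Y\|^2$ is a fixed multiple of $m$ times the squared Hodge norm of $\beta$ for $\omega_\varepsilon$. This Hodge norm is at most the $L^2$ norm of the pulled-back form $\beta$. Since $\omega_\varepsilon\geq\omega$, the upper limit of the latter as $\varepsilon\to0$ is at most $\|\beta\|$.
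\end{enumerate}

Define the closed $(j,j)$-form
$$\pi=\alpha\boxtimes_\G\beta_Y\quad\text{on }M_Y,\qquad\dim M_Y=2j+1 .$$
It is bounded, and satisfies $\|\pi\|^2\lesssim m$ and $\int_{\Delta_Y}\pi=mb$.

Resolve the pull-back of $\mathfrak a$ to $M_{X'}$, and let $\wh M$ be the preimage of $Y$ in the resolution. It is smooth because $Y$ is general. We keep the notation $\varphi$ and $R$ on $\wh M$. From now on we put
$$\theta_1=t\omega_1+C_0\omega_\varepsilon,\qquad\Lambda=\tau\omega_\varepsilon,\qquad\theta_0=\theta_1+\Lambda ,$$
where $\omega_\varepsilon$ is pulled back from $Y$, and $\tau\geq1$ is a constant to be chosen independently of $t$.

Let $c$ be the smooth part of $dd^c\varphi$ on $\wh M$. It represents $-R$, and $\theta_1+3c\geq0$. By Proposition \ref{potential}(3) and the projection formula, for small $\varepsilon$ we have:
\begin{equation}\label{numbers}
\text{every product of $2j$ factors from $\theta_1$, $\theta_1+3c$, $\omega_\varepsilon$ has degree $O(m)$ on $R$.}
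\end{equation}

Put $k=mb/\int_Y\Lambda^j$. Each component $F$ of $R$ maps either into $\Delta_Y$ or, under $p_2$, into some $Y\cap Z_i$. In the first case, $\pi-k\Lambda^j$ is exact on $\Delta_Y$, and $\theta_1\Lambda^j$ vanishes there for degree reasons. In the second case, $\Lambda^j$ vanishes on $F$, and $\pi$ is exact on $F$ by (a). So in both cases
\begin{equation}\label{restrict}
[\pi]|_F=k[\Lambda^j]|_F,\qquad[\theta_1\Lambda^j]|_F=0 .
\end{equation}
Finally, $\omega_1^2\wedge\pi=0$ and $\omega_\varepsilon\wedge\pi=0$ by primitivity. Hence $\theta_0^2\wedge\pi=0$.

\subsection{The Hodge--Riemann inequality}
Let $h$ be a smooth concave function with $h'=1$ near $-\infty$, which is constant on $[-a,\infty)$ for some large $a$. Define smooth closed forms on $\wh M$ by
$$u=h'(\varphi)\,c+h''(\varphi)\,d\varphi\wedge d^c\varphi,\qquad\kappa=\theta_1+2c-u,\qquad\theta=\kappa+\Lambda .$$
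The form $u$ is supported in the compact set $S=\{\varphi\leq-a\}$, and represents $-R$ in compactly supported cohomology. The difference $c-u$ is $dd^c$ of a function with bounded derivatives. Since $0\leq h'\leq1$, $h''\leq0$ and $\theta_1+3c\geq0$, we have
$$\kappa\geq\theta_1/3,\qquad-C\kappa\leq u\leq C\kappa$$
for an absolute constant $C$.

Write $\simeq$ for equality up to $d$ of an $L^2$ form. By \eqref{restrict}, we have $u\pi\simeq k\,u\Lambda^j$ and $u\theta_0\Lambda^j\simeq0$. As $\theta$ is cohomologous to $\theta_0+u$ by a bounded primitive, it follows that
$$\theta^2\pi\simeq u(2\theta_0+u)\pi\simeq k\,u\,\theta\Lambda^j .$$
Define a homogeneous polynomial $P(\theta,\Lambda)$ of degree $j-1$ by
$$\kappa^n=(\theta-\Lambda)^n=\theta^2P+(-1)^jn\,\theta\Lambda^j+(-1)^n\Lambda^n ,$$
and put
$$w=-(-1)^j\frac kn\,uP,\qquad x=\pi-w .$$
Since $\Lambda^n=0$ on $\wh M$, we get
\begin{equation}\label{error}
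\theta^2x\simeq y:=(-1)^j\frac kn\,u\,\kappa^n .
\end{equation}
Thus $x$ is primitive up to the error $y$.

\begin{lemma}\label{HR}
If $a$ is large enough, then $\displaystyle(-1)^j\int_{\wh M}\theta\,x\,\bar x\geq-O(|k|^2m\tau^{j-1})$.
\end{lemma}

\begin{proof}
Let $\eta$ be a K\"ahler form on $\wh M$ that is comparable to $\theta_0$ at infinity. Then $\theta_\delta=\theta+\delta\eta$ is a complete K\"ahler form. Let $x_\delta$ be the harmonic projection of $x$. It has degree $\dim\wh M-1$. Its primitive part contributes nonnegatively to $(-1)^j\int\theta_\delta x_\delta\bar x_\delta$, and the norm of the remaining part is bounded by a constant times $\|\theta_\delta^2x_\delta\|$. Since $\theta_\delta^2x_\delta$ is harmonic, \eqref{error} gives
$$(-1)^j\int\theta_\delta\,x\,\bar x\geq-C_n\big(\|y\|_{\theta_\delta}+\|(\theta_\delta^2-\theta^2)x\|_{\theta_\delta}\big)^2 .$$
The form $x$ is pointwise bounded with respect to $\theta$, because $\theta\geq\theta_0/3$. So the second norm tends to zero with $\delta$, by dominated convergence.

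The eigenvalues of $\kappa$ with respect to $\theta_\delta$ lie in $[0,1]$, and $u$ is dominated by $\kappa$. Diagonalizing $\kappa$, we see that $|u\kappa^n|^2$ is at most a constant times the $(n+1)$-st elementary symmetric function of these eigenvalues. Hence
$$\limsup_{\delta\to0}\|y\|^2_{\theta_\delta}\lesssim|k|^2\int_S\kappa^{n+1}\theta^{j-1}\lesssim|k|^2\sum_{i\leq j-1}\tau^i\int_S\kappa^{2j+1-i}\omega_\varepsilon^i .$$
Put $\kappa_0=\theta_1+2c$, so that $\kappa-\kappa_0=-u$. Each integral on the right is the sum of intersection numbers on $R$, which are $O(m)$ by \eqref{numbers}, and of $\int_S\kappa_0^{2j+1-i}\omega_\varepsilon^i$. The last term tends to zero as $a\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
We compute the left side of Lemma \ref{HR}. Put
$$V=-\int u\,\kappa^j\Lambda^j .$$
This is $\int_Y\Lambda^j$ times $\lambda^n$ times the multiplicity of $\mathfrak a$ on a general fiber of $p_2$. By Proposition \ref{potential}(2),
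\begin{equation}\label{V}
V\geq4^{-n}\int_Y\Lambda^j\gtrsim m\tau^j .
\end{equation}

First, $\int u\pi\bar\pi=0$ by \eqref{restrict}, and $\omega_\varepsilon\wedge\pi=0$. So
$$\int\theta\pi\bar\pi=t\int\omega_1\pi\bar\pi=O(tm).$$
Second, $P\equiv\theta^{j-1}$ modulo $\Lambda$, and $u\pi\simeq k\,u\Lambda^j$. So
$$\int\theta\pi\bar w=(-1)^j\frac{|k|^2}{n}V .$$
Third, replacing one factor $u$ by the cohomologous form $\kappa-\theta_1$,
$$\int\theta w\bar w=\frac{|k|^2}{n^2}\int u\,(\kappa-\theta_1)\,\theta P^2 .$$
Expand this in $\kappa$, $\theta_1$ and $\Lambda$. Terms with fewer than $j$ factors $\Lambda$ are $O(m\tau^{j-1})$ by \eqref{numbers}. The term containing $\theta_1\Lambda^j$ vanishes by \eqref{restrict}. It remains to find the coefficient of $\kappa^j\Lambda^j$ in $\kappa\theta P^2$. Setting $\kappa=1$ and working modulo $\Lambda^{j+1}$, we have
$$\theta P^2=\frac1{(1+\Lambda)^3}-2(-1)^jn\,\Lambda^j .$$
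So the coefficient is $(-1)^j\big(\binom{n+1}2-2n\big)=(-1)^jn(n-3)/2$.

Adding the three contributions gives
$$(-1)^j\int\theta\,x\,\bar x=-\frac{n+1}{2n}\,|k|^2V+O(tm)+O(|k|^2m\tau^{j-1}).$$
Compare this with Lemma \ref{HR}. By \eqref{V}, we can fix $\tau$, independently of $t$, so large that the terms $O(|k|^2m\tau^{j-1})$ are absorbed. We obtain $|k|^2V\lesssim tm$. On the other hand, the definition of $k$ and \eqref{V} give $|k|^2V\gtrsim m|b|^2/\tau^j$. Therefore
$$|b|^2\lesssim t\,\tau^j .$$
Since $t$ is arbitrarily small, $b=0$. This is a contradiction.
\end{proof}

\begin{remark}
Gysin images have no component of type $(p,0)$. So Theorem \ref{support}, applied to very general linear sections, shows that a generically large cover has no nonzero $L^2$ holomorphic $p$-form for $p<n$. By the $L^2$ index theorem \cite{At}, this gives $\chi(X,K_X)\geq0$. This is the inequality conjectured by Koll\'ar \cite{Ko}, a holomorphic counterpart of the signed Euler characteristic property studied in \cite{LMW}.
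\end{remark}

\end{document}
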